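\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}
\begin{document}

\title{Engel words of large length are not concise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Concise words, Engel words, small cancellation, central extensions}
\subjclass[2020]{20F10, 20F45, 20F06, 20F67}

\begin{abstract}
A group-word is concise if its verbal subgroup is finite in every group in which it has finitely many values. The Engel word $[x,{}_n\,y]$ is known to be concise for $n\leq4$, and to be concise in residually finite groups for all $n$. We solve P.~Hall's problem for Engel words in the negative. For every sufficiently large $n$ there is a torsion-free $2$-generator group in which $[x,{}_n\,y]$ has finitely many values and generates an infinite central subgroup.

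We also show that, for any nontrivial word $u$, the word $[u,{}_n\,y]$ fails to be concise for infinitely many $n$. Hence residual finiteness cannot be omitted from the theorem of Acciarri and Shumyatsky on the words $[w^q,{}_n\,y]$.
\end{abstract}

\maketitle

\section{Introduction}

For a group-word $w$ and a group $G$, let $w(G)$ be the subgroup generated by the values of $w$ in $G$. One calls $w$ concise in a class of groups if, within that class, finiteness of the set of values forces finiteness of $w(G)$. When no class is mentioned, the class of all groups is meant. P.~Hall asked whether every word is concise (see \cite{TS}), and Ivanov \cite{Iv1} found a counterexample. His word is built from high powers, so that the methods developed for the Burnside problem apply to it.

This left the problem open for the words of everyday use. Multilinear commutator words are concise \cite{W}. The most prominent undecided case is that of the Engel words
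\[
[x,{}_0\,y]=x,\qquad [x,{}_{n+1}\,y]=[[x,{}_n\,y],y].
\]
Their conciseness for $n\leq4$ was proved by Abdollahi and Russo \cite{AR} and by Fern\'andez-Alcober, Morigi and Traustason \cite{FMT}. Detomi, Morigi and Shumyatsky \cite{DMS} showed that all Engel words are concise in residually finite groups. Acciarri and Shumyatsky \cite{AS} extended this to the words $[w^q,{}_n\,y]$, where $w$ is a multilinear commutator word and $q\geq1$. Our main result is that the answer for arbitrary groups is negative.

\begin{theorem}\label{main1}
The word $[x,{}_n\,y]$ is not concise if $n$ is sufficiently large. More precisely, there is a torsion-free $2$-generator group in which this word has finitely many values, all central and not all trivial.
\end{theorem}

The construction also applies to each of the families of words of Engel type treated in \cite{AS}.

\begin{theorem}\label{main2}
Let $u$ be a nontrivial word not involving $y$. There are infinitely many $n$ for which $[u,{}_n\,y]$ is not concise.
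\end{theorem}

The groups in Theorem \ref{main1} come from ultraproducts of the following ones. Ultraproducts were used in this way by Fern\'andez-Alcober and Morigi \cite{FM}.

\begin{theorem}\label{main3}
For every sufficiently large $n$ there is a number $b$ with the following property. For all sufficiently large primes $p$ there is a group of exponent $p$ in which $[x,{}_n\,y]$ has at most $b$ values and generates a central subgroup of order $p$.
\end{theorem}

The group in Theorem \ref{main1} is $(n+1)$-Engel, and it is not nilpotent, since all words are concise in nilpotent groups \cite{TS}. So the proof necessarily includes a construction of finitely generated non-nilpotent groups with an Engel law. Their existence is an old question (see \cite[Question 3.1]{dE}), towards which Rips and Juh\'asz have announced a combinatorial approach. Our examples are not residually finite, and they do not decide whether all words are concise in residually finite groups.

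We use iterated small cancellation in the geometric form of Delzant and Gromov \cite{DG} and Coulon \cite{C1,C2}. Besides cyclic subgroups, we make finite certain free products generated by $y$ and a distant term of an Engel sequence. This creates arbitrarily large finite subgroups, as in Burnside groups of even exponent. The idea of controlling such subgroups by identities is taken from \cite{Iv2,C2}, and that of placing the word values in a central extension from \cite{Iv1}. To obtain few values, we arrange that only boundedly many Engel sequences, up to conjugacy, have the greatest length.

We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. The subgroup generated by the $p$th powers in $H$ is $H^p$, and $H_{[t]}=\gamma_{t+1}(H)H^p$.

\section{Preliminaries}

\subsection{Hyperbolic spaces}
Unless stated otherwise, groups act properly and cocompactly by isometries on proper geodesic $\delta$-hyperbolic spaces, where $\delta$ is the absolute constant of Theorem \ref{sc}. Constants implied by $O(\cdot)$ are absolute. We freely use approximation by trees and stability of local quasigeodesics; see \cite{BH,C1}.

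The distance between $x$ and $x'$ is $|x-x'|$, and $\|g\|$ is the stable translation length of $g$. Let $A_g$ be the set of points whose displacement by $g$ is within $8\delta$ of the infimum. It is $O(1)$-quasiconvex, and
\begin{equation}\label{disp}
|x-gx|=\|g\|+2d(x,A_g)+O(1).
\end{equation}
Thus, if $g$ moves the ends of a geodesic by at most $r$, it moves all points of the geodesic by at most $r+O(1)$, and those at distance at least $r$ from the ends by $\|g\|+O(1)$.

A subgroup is \emph{elementary} if it is finite or virtually infinite cyclic. In the absence of involutions, an infinite elementary subgroup has the form $K\rtimes\langle h\rangle$ with $K$ finite. The \emph{core} of a finite subgroup is the nonempty set of points whose orbits have diameter at most $100\delta$. The core, or \emph{axis}, of an infinite elementary subgroup is the union of the geodesics joining its two limit points.

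For an infinite quasiconvex subgroup $H$, let $Y(H)$ be the closed $100\delta$-neighbourhood of the union of all geodesics joining limit points of $H$. This set is strongly quasiconvex, that is, it is $2\delta$-quasiconvex and its length metric exceeds the ambient metric by at most $8\delta$. The \emph{overlap} of two sets is the diameter of the intersection of their $100\delta$-neighbourhoods, or $0$ if this is empty.

\subsection{Small cancellation}
Let $\mathcal Q$ be a $G$-invariant family, with finitely many orbits, of pairs $(Y,R)$. Here $Y\subseteq X$ is closed and strongly quasiconvex, and $R$ is a normal subgroup of the stabilizer $S$ of $Y$ which is cocompact on $Y$. Form $\dot X$ by attaching to each $Y$ a hyperbolic cone of radius $\rho$. Let $\bar G$ and $\bar X$ be the quotients of $G$ and $\dot X$ by the normal subgroup generated by all the groups $R$. The following theorem goes back to \cite{DG}; for this form see \cite{C1} and \cite[Section 4]{C2}.

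\begin{theorem}\label{sc}
There are positive constants $\delta_0$, $\delta\geq1$, $\Delta_0\leq1/10$ and $\rho_0$ with the following property. Let $X$ be $\delta'$-hyperbolic, with $\delta'\leq\delta_0$ used in the above definitions, and let $\rho\geq\rho_0$. Suppose that the sets in distinct members of $\mathcal Q$ have overlap at most $\Delta_0$, and that the nontrivial elements of each $R$ move every point by at least $10\pi\sinh\rho$. Then:
\begin{enumerate}
\item $\bar X$ is proper, geodesic and $\delta$-hyperbolic, and $\bar G$ acts on it properly and cocompactly;
\item $S/R$ maps isomorphically onto the stabilizer in $\bar G$ of the corresponding apex;
\item if $0<r\leq\rho/20$ and $x\in\dot X$ is at distance at least $2r$ from all apices, then $B(x,r)$ maps isometrically onto $B(\bar x,r)$, and no nontrivial element of $\ker(G\to\bar G)$ fixes $x$.
\end{enumerate}
\end{theorem}

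We need some properties of the cones from the same sources. The map $X\to\dot X$ does not increase distances. Two points of $X$ at distance $t<2\rho$ in $\dot X$ are at distance at most $\pi\sinh(t/2)$ in $X$. Distinct apices are at least $2\rho$ apart. The \emph{base} of $\dot X$ or $\bar X$ is the image of $X$, and the \emph{depth} of a point is its distance from the base. A ball about a point of depth $t$, of radius less than $t$, lies in one cone, and distances from its centre can be computed in that cone. In particular, an element moving this point by less than $t$ fixes the apex. Finally, the cone distance $d$ between the points over $w,w'\in Y$ at distance $r$ from the apex is given by
\begin{equation}\label{cone}
\sinh\frac d2=\sinh r\,\sin\frac\theta2,\qquad
\theta=\min\Big\{\pi,\frac{|w-w'|_Y}{\sinh\rho}\Big\}.
\end{equation}

\subsection{Engel sequences}
To a pair $(y,y_0)$ of group elements we attach
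\[
y_{j+1}=y_jyy_j^{-1},\qquad H_j=\langle y,y_j\rangle,\qquad d_j=d(A_y,A_{y_j}),
\]
the last being defined when an action is given. We call $(y,y_0)$ a \emph{conjugate pair} if $y_0$ is conjugate to $y$. Induction shows that $y_j^{-1}y\in\gamma_{j+1}(H_0)$. Hence $y_{j+c}=y$ if $H_j$ is nilpotent of class at most $c$. It also shows that
\begin{equation}\label{engel}
[x,{}_{j+1}\,y]=(y_j^{-1}y)^{y^{j+1}}
\quad\text{if}\quad y_0=(yx^{-1})y(yx^{-1})^{-1}.
\end{equation}
Every conjugate pair arises in this way from some $x$.

\begin{lemma}\label{double}
For a conjugate pair we have $d_{j+1}\leq2d_j+\|y\|+O(1)$. There is an absolute constant $D_0$ such that, if $d_0\geq D_0$, then:
\begin{enumerate}
\item $d_{j+1}\geq2d_j-O(1)$ and $d_j\geq2^{j-1}d_0$;
\item if $g$ is a product of $2t$ letters, alternately $y^{\pm1}$ and $y_0^{\pm1}$, then $\|g\|\geq td_0$. If $e$ is a shortest segment from $A_y$ to $A_{y_0}$, the axis of $g$ follows within $O(1)$ the translates of $e$ by the successive prefixes of $g$, with gaps at most $\|y\|+O(1)$, and continues periodically.
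\end{enumerate}
\end{lemma}
\begin{proof}
The upper bound follows from \eqref{disp}. The same formula shows that a geodesic from the midpoint $z$ of $e$ to $y^{\pm1}z$ follows half of $e$ and then half of $y^{\pm1}e$, and likewise for $y_0$. The broken geodesic through the successive translates of $z$ therefore has long sides and Gromov products $O(1)$ at its vertices. This gives (2). Applying the same argument to the path from $A_y$ through $z$ and $y_0z$ to $y_0A_y=A_{y_1}$ gives (1).
\end{proof}

\begin{lemma}\label{triangle}
Let $k^2\sigma k=\tau$, where $\sigma,\tau$ preserve an $O(1)$-quasiconvex set $Y$. Suppose that the overlap $u$ of $Y$ and $kY$ is finite. Then $k$ and $k^2\sigma$ move some common point by at most $u+O(1)$. If $Y$ is an axis whose ends are fixed by $\sigma$ and $\tau$, they move some common point by $O(1)$.
\end{lemma}
\begin{proof}
Put $Y_i=k^{i-1}Y$. The elements $k$ and $k^2\sigma$ take $(Y_1,Y_2)$ to $(Y_2,Y_3)$ and $(Y_3,Y_1)$, respectively. We argue in a tree; approximation by a tree adds errors $O(1)$. If the three sets are disjoint, they are equidistant, so the three bridges have a common midpoint. Both elements fix it. Otherwise the sets have a common point, which both elements move by at most $u$.

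Now let the $Y_i$ be oriented lines and $u>0$. The three intersections have equal lengths, and the three pairs have the same relative orientation. If the lines share a nontrivial segment, at most one intersection continues beyond each of its ends. The intersections therefore coincide, and their midpoint is fixed. Otherwise the intersections are the legs of a tripod, and each pair of lines runs along its common leg in opposite directions. Both elements then fix the centre of the tripod.
\end{proof}

\begin{lemma}\label{magnus}
Let $H=\langle y\rangle*\langle y_0\rangle$, with factors of prime order $p$, and let $1\leq t<p-1$.
\begin{enumerate}
\item $H_{[t]}$ is torsion-free. An element of infinite order and cyclically reduced syllable length at most $t$ is not conjugate modulo $H_{[t]}$ to an element of either factor.
\item $y_t^{-1}y\in H_{[t]}\setminus H_{[t+1]}$.
\end{enumerate}
\end{lemma}
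\begin{proof}
Send $y$ to $1+\xi$ and $y_0$ to $1+\eta$ in the free associative $\mathbb F_p$-algebra modulo terms of degree greater than $t$. This kills $H_{[t]}$ and is injective on both factors. For $2s\leq t$, the sum of the coefficients of $(\xi\eta)^s$ and $(\eta\xi)^s$ is a conjugacy invariant. It is zero on the factors and equals $\prod a_ib_i$ on $y^{a_1}y_0^{b_1}\cdots y^{a_s}y_0^{b_s}$. This proves (1). For (2), truncate one degree later. The leading term of $y_t-y$ is the nonzero Lie product $[\eta,{}_t\,\xi]$.
\end{proof}

\section{Admissible actions}

The constants are chosen in the order
\[
D_0,\ D_1,\ D_2,\ D_3,\ D,\ B;\qquad \rho,\ c_0,\ C,\ L,\ p.
\]
The first six are absolute and are specified where they are needed; $B$ is an integer. Each of the others is sufficiently large in terms of its predecessors, and $p$ is prime. We put
\[
c=c_0+2B+1,\qquad m=2c+40,\qquad \lambda=\Delta_0/(1000L).
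\]
No constant depends on $p$. An action of $G$ on $X$ is \emph{admissible} if it has the following five properties.
\begin{itemize}
\item[(A1)] Elements of finite order have order dividing $p$, and $p\|g\|\geq L^2$ for all other $g\in G$.
\item[(A2)] Let $k,h_1,\dots,h_l\in G$. Let $P\ni1$ be the vertex set of a finite subtree of the Cayley tree of the free group on the symbols $h_i$, and put
\[
P^+=\{\omega\in P:\ \omega h_1,\dots,\omega h_l\in P\}.
\]
If $\langle k^\omega:\omega\in P\rangle$ is finite, the elements $k^\omega$ with $\omega\in P^+$ satisfy every relation which, as a word in $k,h_1,\dots,h_l$, is a law of nilpotent groups of class $c$.
\item[(A3)] A subset of $G$ which moves two points at distance at least $C$ by at most $D_1$ generates an elementary subgroup. Each $A_g$ lies in the $C$-neighbourhood of the core of $\langle g\rangle$.
\item[(A4)] If $k^2\sigma k=\tau$ and $\langle\sigma,\tau\rangle$ is elementary, then $\langle k,\sigma\rangle$ is elementary.
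\item[(A5)] If $|x-x'|=r\geq D_2$ and each of $s,s'\in G$ interchanges $x$ and $x'$ up to an error of $r/100$, then $\langle s,s'\rangle$ is finite.
\end{itemize}

A free group of rank two acting on its Cayley tree, with edges of length $2^{-N}$, is an example as soon as $p\geq2^NL^2$. Indeed, the action is free, so (A2) is trivial and (A5) is vacuous. For the first part of (A3), commutators of elements of the subset fix a point. Property (A4) follows from the proof of Lemma \ref{triangle}.

In the rest of this section and in the next one the action is admissible.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Elementary subgroups are nilpotent of class at most $c$. If $E=K\rtimes\langle h\rangle$ is infinite elementary, then $E^p=\langle h^p\rangle$.
\item There is $\nu=O(c)$ such that a subset moving two points at distance at least $C+\nu(1+r)$ by at most $r$ generates an elementary subgroup.
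\item If $g^i\neq1$, then $|x-gx|\leq|x-g^ix|+O(C)$ for all $x$.
\item If $E$ is a finite subgroup, $\sigma_1,\sigma_2\in E$ and $g\sigma_1g\sigma_2g\in E$, then $g\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $K$ is a finite normal subgroup of $E$, then (A2), with $P$ a large ball, gives $[K,{}_c\,E]=1$. If also $E/K$ is cyclic, then $E'=[K,E]$. Since $p>c$ and $K^p=1$, the Hall--Petrescu formula shows that taking $p$th powers is an endomorphism of $E$.

(2) Discard segments of length $O(c(1+r))$ at both ends of the geodesic. If all given elements have stable length at most $D_1/2$, apply (A3) to what remains. Otherwise one of them, $h$, has its axis within $O(1)$ of the middle part. Let $g$ be another and put $k=[g,h]$. The elements $k^{h^i}$, $0\leq i\leq c+1$, move the remaining segment by $O(1)$. We choose $D_1$ to be more than twice the absolute errors occurring here. Then these elements generate an elementary group.

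If $k$ has finite order, this group is finite, and $[k,{}_c\,h]=1$ by (A2). So $k$ lies in a finite group normalized by $h$. If $k$ has infinite order, then $k$ and $k^h$ have the same limit points. In both cases $k$ lies in the maximal elementary subgroup containing $h$. Hence so does $h^g$, and therefore so does $g$.

(3) The groups $\langle g\rangle$ and $\langle g^i\rangle$ have the same core. Use \eqref{disp} and (A3).

(4) For $k=g\sigma_1$ we have $k^2\sigma k=\tau$ with $\sigma,\tau\in E$. The group $\langle k,\sigma\rangle$ is elementary by (A4) and does not map onto $\mathbb Z$, so it is a finite $p$-group. As $p\neq3$, it is generated by $\sigma$ and $\tau$ modulo its Frattini subgroup. Thus $k\in E$.
\end{proof}

The purpose of (A4) and (A5) is to prevent an Engel sequence from staying in a bounded region for a long time.

\begin{lemma}\label{separate}
There is an absolute constant $D_3$ with the following property. If $(y,y_0)$ is a conjugate pair, $\|y\|\geq D_3$ and $H_0$ is not elementary, then $d_j\geq D_0$ for some $j=O(C)$.
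\end{lemma}
\begin{proof}
Let $\ell=\|y\|$, and let $u_j$ be the overlap of the axes $\alpha$ and $\alpha_j$ of $y$ and $y_j$. Note that $\alpha_{j+1}=y_j\alpha$. Lemma \ref{basic}(2) gives $u_0=O(C\ell)$, and $u_{j+1}=u_j-\ell+O(1)$ as long as $u_j\geq2\ell$. So we may assume that $u_0\leq2\ell$. We claim that then $d_j\geq D_0$ for some $j\leq10$.

Suppose that there are counterexamples with $\ell\to\infty$, where $c,C,L,p$ are allowed to vary. Divide distances by $\ell$ and pass to an ultralimit. We get isometries of an $\mathbb R$-tree, of translation length $1$, with $\alpha_j\cap\alpha\neq\emptyset$ for $j\leq10$. In a tree, $u_j<1$ implies $\alpha_{j+1}\cap\alpha=\emptyset$, and $u_j>1$ implies $u_{j+1}=u_j-1$. Hence, for $j\leq8$, either $u_j=1$ or $u_j\geq2$. After shifting the index by at most one, $u_0=1$.

Suppose that $u_j=1$ and $j\leq3$. Identify $\alpha$ with $\mathbb R$ so that $\alpha\cap\alpha_j=[0,1]$ and $y_j(1)=0$. Let $t=y^{\pm1}$ be the translation by $+1$. The element $y_jt$ fixes $0$ and takes $\alpha$ to $\alpha_{j+1}$. It takes the negative ray to a ray starting along $\alpha_j\setminus\alpha$, and the positive ray to one meeting $\alpha_j$ only in $0$. It follows that
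\[
\alpha\cap\alpha_{j+1}=[-u_{j+1},0],
\]
that $y$ and $y_{j+1}$ translate this interval in opposite directions, and that $s=ty_jt$ acts on $[0,u_{j+1}]$ by $a\mapsto1-a$.

If $u_{j+1}\geq2$, both $tst^{-1}$ and $t^2s$ reverse $[1,2]$. By (A5), in almost all of the original groups they generate a finite subgroup. This subgroup has odd order and contains their product $(ts)^2$. So it contains $ts$ and then $t$, which is absurd. Thus $u_{j+1}=1$.

Now use the coordinates belonging to $j=1$, in which $t=y$. The element $s=yy_1y$ reverses $[0,1]$. Likewise $yy_2y$ reverses $\alpha\cap\alpha_2=[-1,0]$, so $y^2y_2=ysys^{-1}y$ reverses $[0,1]$. By (A5), the group $\langle s,ysys^{-1}y\rangle$ is finite in almost all of the original groups. By Lemma \ref{basic}(4) it contains $y$, a contradiction.
\end{proof}

A conjugate pair is \emph{small} if its two elements move a common point by at most $D$. We choose $D$ so that every conjugate pair with $\|y\|<D_3$ and $d_0<D_0$ is small.

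\section{On the subgroups generated by an Engel sequence}

A \emph{frame} is a conjugate pair $(y,y_0)$ of elements of order $p$ with $d_0\geq D_0$ and $L\leq d_m\leq3L$. In this section $x\approx x'$ means that $|x-x'|=o(L)$ as $L\to\infty$, with $c$ and $C$ fixed. The arguments apply to arbitrary sequences of admissible actions. Their exact conclusions therefore hold once $L$ is large in terms of $c$ and $C$.

Fix a frame. Let $[o,o_0]$ be a shortest segment from $A_y$ to $A_{y_0}$. Put $o_{j+1}=y_jo\in A_{y_{j+1}}$ and let $e_j$ be the oriented segment $[o,o_j]$. By \eqref{disp} and Lemma \ref{double}, for $j\leq m$ both $d_j$ and the length of $e_j$ equal $2^{j-m}d_m$ up to an error independent of $L$. With such an error,
\begin{equation}\label{fold}
e_{j+1}\text{ consists of $e_j$ followed by the reverse of $y_je_j$.}
\end{equation}

By Lemma \ref{basic}(3), the Gromov product of $o_j$ and $y^io_j$ at $o$ is bounded independently of $L$ and $p$ whenever $y^i\neq1$. The same holds for $y_j$ at $o_j$. Stability of broken geodesics now gives
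\[
H_j=\langle y\rangle*\langle y_j\rangle\qquad(0\leq j\leq m).
\]
It also shows that $H_j$ is quasiconvex, and that reduced paths in its Bass--Serre tree, drawn with the translates of $e_j$ as edges, stay boundedly close to geodesics. The union of these edges is boundedly close to $Y(H_j)$. An element of $H_m$ of cyclically reduced syllable length $2t$ has stable length at least $tL$.

Let $K$ be the largest finite subgroup normalized by $H_c$. It fixes the limit points of $H_c$, so it moves the points of $Y(H_c)$ by $O(1)$.

\begin{lemma}\label{kernel}
If $2c+2\leq j\leq m$, $ko\approx o$ and $ko_j\approx o_j$, then $k\in K$. All $y_i$ with $i\geq c$ act on $K$ in the same way as $y$.
\end{lemma}
\begin{proof}
Suppose that $k$ has infinite order. By (A3) its axis follows $e_j$ up to $o(L)$, and $\|k\|=o(L)$. Some power $k'$ of $k$ then satisfies $k'o_j\approx o_{j-1}$ and $k'o_{j-1}\approx o$. So $k'y_{j-1}$ interchanges $o$ and $o_{j-1}$ up to $o(L)$, contrary to Lemma \ref{basic}(3). Thus $k$ has finite order.

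Consider the set of words in $y,y_0$
\[
P_j=\{y_{j-1}^{\epsilon_{j-1}}\cdots y_1^{\epsilon_1}y_0^{\epsilon_0}:\ \epsilon_i\in\{0,1\}\}.
\]
It is connected in the Cayley tree, because $P_{j+1}=P_j\cup y_jP_j$ and $y_jy_{j-1}=y_{j-1}y$. By \eqref{fold}, the segments $\omega e_0$ with $\omega\in P_j$ lie along $e_j$. Hence the elements $k^\omega$ move $o$ and $o_0$ by $o(L)$. By Lemma \ref{basic}(2) they generate an elementary group, which is finite since they have finite order.

Apply (A2) with $h_1=y_0^{-1}$ and $h_2=y$. Let $Q$ consist of the words in $P_j$ with $\epsilon_i=0$ for $i<c$. Since $y_0y=y_1y_0$, we have $Qy_0\subseteq P_j^+$. In groups of class $c$ the law $y_i=y$ holds for $i\geq c$. So for $\omega\in Q$ the element $k^\omega$ depends only on $i=\sum\epsilon_l$; denote it by $k_i$. The law $[k,{}_c\,y]=1$ similarly gives $k_c\in\langle k_0,\dots,k_{c-1}\rangle$.

For $i\leq c$ we can represent $k_i$ using only factors of index at least $c+2$. Hence $k_i^{y_c}=k_{i+1}=k_i^{y_{c+1}}$. So $y_c$ and $y_{c+1}$ normalize the finite group $\langle k_0,\dots,k_{c-1}\rangle$ and act on it alike. The same is then true of $y=y_c^{-1}y_{c+1}y_c$. Thus $k\in K$ and $k^{y_c}=k^y$. Every element of $K$ satisfies the hypothesis, so the last assertion follows.
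\end{proof}

The next lemma says that an Engel sequence can be recognized from a geodesic along which it runs. Primes mark the objects attached to a second frame.

\begin{lemma}\label{align}
Let $m-20\leq j\leq m$ and $d_j\leq d'_j$. Suppose that $Y(H_j)$ and $Y(H'_j)$ have overlap at least $100d'_j$. Then $Y(H_j)=Y(H'_l)$ and $d_j=d'_l+o(L)$ for some $l\in\{j,j-1\}$. If the second frame is obtained from the first by conjugation by $g$, then $g\in KH_j$.
\end{lemma}
\begin{proof}
Take a geodesic running along both sets, divide lengths by $d_j$, and pass to a subsequence along which the positions of the vertices on it converge. We get an interval of length about $100a$, where $a=\lim d'_j/d_j\in[1,3]$. All points considered below are taken in its middle part.

By \eqref{fold}, the vertices of the trees of $H_{j-i}$ and $H'_{j-i}$, for $0\leq i\leq5$, occur at the points of
\[
\Lambda_i=2^{-i}\mathbb Z\qquad\text{and}\qquad\Lambda'_i=q_0+2^{-i}a\mathbb Z.
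\]
Write $q\sim^\pm q'$ if some sequence of group elements induces in the limit the map $q+t\mapsto q'\pm t$ for all small $|t|$. These relations are symmetric and compose with multiplication of signs. By Lemma \ref{basic}(3), we never have $q\sim^-q$.

Of two adjacent edges of a tree, each is taken to the other by an element fixing their common vertex. So a point $q\notin\Lambda_i$ is related with sign $-$ to its mirror image in an adjacent point of $\Lambda_i$. Consequently
\begin{equation}\label{moves}
\begin{aligned}
q&\sim^+q+2^{1-i}&&\text{if }q\notin\Lambda_i,\\
q&\sim^-q+2^{1-i}&&\text{if $i\geq1$ and }q\in\Lambda_i\setminus\Lambda_{i-1}.
\end{aligned}
\end{equation}
The same holds for $\Lambda'_i$, with $2^{1-i}a$ in place of $2^{1-i}$.

Choose $q\in\Lambda'_5\setminus\Lambda'_4$ so that neither $q$ nor $q+a/16$ is an integer. If $q+2\notin\Lambda'_5$, then
\[
q\sim^+q+2\sim^+q+2+a/16\sim^+q+a/16\sim^-q,
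\]
which is impossible. Hence $64/a$ is an integer. Interchanging the frames shows that $64a$ is an integer. Thus $a=1$ or $a=2$; put $l=j$ or $l=j-1$ accordingly. Renumber the sets $\Lambda'_i$ to start from the tree of $H'_l$. Now \eqref{moves} with $i=1$ shows that $\Lambda'_1=\Lambda_1$.

The relations also determine the orientation of an edge. Parametrize $e_t$ by $[0,1]$. Near $1/2$ and $1/4$ it is the image, under $y_{t-2}$ and $y_{t-3}$ respectively, of the path which enters $o$ along $e_{t-3}$ and leaves along $ye_{t-3}$. Therefore $1/2\sim^+1/4\sim^-3/4$, and this pattern is incompatible with its reverse. So the edges of the trees of $H_{j-1}$ and $H'_{l-1}$ on our interval have the same orientations. By \eqref{fold}, their initial points form $\Lambda_0$ and $\Lambda'_0$. Hence $\Lambda_0=\Lambda'_0$, and these edges too have the same orientations.

Conjugate the frames by suitable elements of $H_j$ and $H'_l$, which changes neither these groups nor $K$. We may then assume that $o'\approx o$ and $o'_l\approx o_j$. For $i=1,2$ we have $o'_{l-i}\approx o_{j-i}$, and $y_{j-i}^{-1}y'_{l-i}$ moves $o$ and $o_{j-i}$ by $o(L)$. By Lemma \ref{kernel} it lies in $K$. Since $y=y_{j-2}^{-1}y_{j-1}y_{j-2}$, we obtain $y'\in Ky$ and $y'_l\in Ky_j$. Thus $KH'_l=KH_j$ and $Y(H'_l)=Y(H_j)$.

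If the frames are conjugate by $g$, then $l=j$, and we have shown that an element of $H_jg^{\pm1}H_j$ moves $o$ and $o_j$ by $o(L)$. Apply Lemma \ref{kernel} again.
\end{proof}

In particular, the stabilizer of $Y(H_j)$ is $K\rtimes H_j$ for $m-20\leq j\leq m$.

\begin{lemma}\label{closed}
Let $S=KH_m$. If $\sigma,\tau\in S$ and $k^2\sigma k=\tau$, then $k\in S$.
\end{lemma}
\begin{proof}
Put $Y=Y(H_m)$. Suppose first that $Y$ and $kY$ have overlap less than $L/100$. By Lemma \ref{triangle}, the elements $\sigma$, $\tau$ and $\sigma\tau$ have stable length less than $L$, and hence finite order. So $\langle\sigma,\tau\rangle$ fixes a vertex of the Bass--Serre tree and is finite. Now use Lemma \ref{basic}(4).

Otherwise Lemma \ref{align} gives $k\in KH_{m-20}$. Working modulo $K$, it remains to show that $k\in H_j$ and $\sigma,\tau\in H_{j+1}$ imply $k\in H_{j+1}$. The normal closure of $y$ in $H_j$ has index $p$, so it contains $k$. It has $H_{j+1}$ as a free factor. Apply the proof of Lemma \ref{triangle} to the tree of this free product, with $Y$ the vertex fixed by $H_{j+1}$. We find that $k$ and $\sigma$ have a common fixed point. This point is $Y$ unless $\sigma=\tau=1$, in which case $k^3=1$ and $k=1$.
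\end{proof}

\section{The inductive step}

\subsection{The quotient}
Let $G$ act admissibly on $X$. Choose $c'$ with $c_0\leq c'\leq c$ such that all finite subgroups of $G$ have class at most $c'$; the choice $c'=c$ is always allowed. The family $\mathcal Q$ has members of two kinds.
\begin{itemize}
\item[(I)] $S$ is a maximal elementary subgroup containing an element $h$ with $0<\|h\|\leq D$, and $Y=Y(S)$, $R=S^p$.
\item[(II)] $Y$ is maximal among the sets $Y(H_m)$ attached to frames, $S=KH_m$ is its stabilizer, and $R=S_{[c']}$.
\end{itemize}
By Lemma \ref{align}, a proper inclusion $Y(H_m)\subset Y(H'_m)$ forces $Y(H'_m)=Y(H_{m-1})$ and $d_m=2d'_m+o(L)$. There cannot be two such inclusions in succession. So for every frame, $KH_m$ or $KH_{m-1}$ is a stabilizer of kind (II). There are finitely many orbits in $\mathcal Q$ because the action is proper and cocompact.

For kind (II), put $V=K\langle y\rangle$. By Lemma \ref{kernel} there is a retraction $\varphi:S\to V$ with $\varphi(y_m)=y$. It gives an embedding
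\begin{equation}\label{embed}
S/(H_m)_{[c']}\hookrightarrow V\times H_m/(H_m)_{[c']}.
\end{equation}
Hence $R=(H_m)_{[c']}$, and $\varphi$ factors through $S/R$. A finite subgroup of $S$ is conjugate in $S$ into $V$ or $K\langle y_m\rangle$. On the latter group $\varphi$ is conjugation by $y_{m-1}y^{-1}$. Therefore
\begin{equation}\label{retract}
\text{on each finite subgroup of $S$, the map $\varphi$ is a conjugation in $G$.}
\end{equation}
For both kinds, $S/R$ is finite, of exponent $p$ and class at most $c$.

Distinct sets in $\mathcal Q$ have overlap at most $400L$. For two of kind (I) this follows from Lemma \ref{basic}(2), and for two of kind (II) from Lemma \ref{align}. In the mixed case a longer overlap would give a conjugate of $h$ moving $o$ and $o_m$ by $o(L)$, contrary to Lemma \ref{kernel}. Nontrivial elements of $R$ have stable length at least $L^2$ for kind (I), and at least $c_0L/2$ for kind (II) by Lemma \ref{magnus}(1).

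Let $\lambda X$ be $X$ with distances multiplied by $\lambda$. Since $\lambda L=\Delta_0/1000$ is absolute, and $c_0$ and $L$ are large in terms of $\rho$, Theorem \ref{sc} applies to $\lambda X$ and $\mathcal Q$. Let $(\bar G,\bar X)$ be the result. For the rest of this section, lengths in $X$ are measured in $\lambda X$ unless we say otherwise. Errors $O(C)$ in the original metric become less than $1$.

\subsection{Lifts}
If a subset $\bar\Sigma$ of $\bar G$ moves a point by $O(1)$, then it fixes an apex or moves a point $\bar x$ of the base by $O(1)$. In the latter case choose a preimage $x$. By Theorem \ref{sc}(3), each element of $\bar\Sigma$ has a unique preimage in $G$ moving $x$ by the same distance in $\dot X$. We call it the \emph{lift at $x$}. It moves $x$ by $O(1)$ in $\lambda X$ too. Lifting preserves relations of bounded length. In particular, on a subgroup moving $\bar x$ by $O(1)$ it is an injective homomorphism.

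Suppose that $\bar\Sigma$ moves all points of a geodesic issuing from $\bar x$ by $O(1)$. Lift the geodesic from $x$ for as long as its depth is at most $\rho/2$. By continuity and Theorem \ref{sc}(3), the lift $\Sigma$ at $x$ moves all points of the lifted path by $O(1)$. So $\Sigma$ is also the lift at each point of the base on this path. If the path reaches depth $\rho/2$, then $\Sigma$ lies in the stabilizer $S$ of the cone reached. We refer to this argument as \emph{following the geodesic}.

\begin{lemma}\label{lifts}
Any two lifts of a finite subgroup of $\bar G$ are conjugate in $G$, as homomorphisms. Any two lifts of an element are conjugate in $G$, or else both have stable length at least $L$ in the original metric.
\end{lemma}
\begin{proof}
Follow a geodesic between the two points of the base. Up to conjugacy, the lift can change only when the geodesic crosses a cone and reaches depth $\rho/2$. Following it inwards from both sides, we may take the lifts at the points of entry and exit to lie in the same $S$. They have the same image in $S/R$. It suffices to compare such lifts $g,g'$, each of stable length $O(1)$.

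For kind (I), the element $g^{-1}g'\in R$ has stable length $O(1)$, so $g=g'$. For kind (II), the images of $g$ and $g'$ in $H_m$ have cyclically reduced length $O(1)$, and hence less than $c_0$. By Lemma \ref{magnus}(1), both have finite order or both have infinite order. In the latter case both have original stable length at least $L$. Finally, two lifts of a finite subgroup, or two lifts of finite order of an element, have the same image under $\varphi$. They are conjugate by \eqref{retract}.
\end{proof}

\begin{lemma}\label{quasi}
Let $g\in G$ have infinite order, and suppose that its axis has overlap $O(1)$ with every set in $\mathcal Q$. Then a geodesic $\gamma$ joining its limit points maps to a quasigeodesic of $\bar X$ with absolute constants. In particular, $\|g\|=O(\|\bar g\|)$.
\end{lemma}
\begin{proof}
Map $\dot X$ to $\gamma$ by projecting radially to the base, arbitrarily at the apices, and then to a nearest point of $\gamma$. Each cone has image of diameter $O(1)$. Two points at distance at most $1$ lie in one cone or have radial projections at distance at most $\pi\sinh(5/2)$ in $\lambda X$. So the map is coarsely Lipschitz, and $\gamma$ is a quasigeodesic of $\dot X$ with absolute constants. Its subpaths of length $\rho/20$ map isometrically to $\bar X$. As $\rho$ is large, stability of local quasigeodesics finishes the proof.
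\end{proof}

\begin{proposition}\label{step}
The action of $\bar G$ on $\bar X$ is admissible.
\end{proposition}
\begin{proof}
\emph{Properties (A1) and (A3).} A finite subgroup fixes an apex or has a lift. In both cases its exponent divides $p$.

Suppose that $\bar\Sigma$ moves two points at distance at least $C$ by at most $D_1$ and fixes no apex. Following the geodesic, we find a lift moving two points of $\lambda X$ at distance at least $C-O(1)$ by $O(1)$. The distance required in Lemma \ref{basic}(2), after rescaling, is $\lambda C+O(c)$. Since $C$ is large in terms of $c$, the lift generates an elementary group, and so does $\bar\Sigma$.

The remaining assertions about an element $\bar g$ are automatic if $\|\bar g\|$ exceeds a suitable absolute constant. Otherwise $\bar g$ moves any $\bar x\in A_{\bar g}$ by $O(1)$. If it fixes an apex within distance $\rho+O(1)$ of $\bar x$, we are done. So we may assume that $\bar x$ is in the base. Let $g$ be the lift at $x$. By (A3), $x$ is within $O(1)$ of the core of $\langle g\rangle$. If $g$ has finite order, this core maps into the core of $\langle\bar g\rangle$. If $g$ has infinite order and lies in some $S$, then $x$ is within $O(1)$ of $Y$, and there is an apex as above.

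In the last case $\|g\|>\lambda D$ and $g$ stabilizes no $Y$ in $\mathcal Q$. Its axis has overlap at most $\|g\|+1$ with each $Y$, since $Y$ and $gY$ have overlap at most $\Delta_0$. By Lemma \ref{quasi}, $\bar x$ is within $O(1)$ of the axis of $\bar g$, and $\|\bar g\|$ is at least a positive absolute multiple of $\lambda$. This suffices, as $p$ is large in terms of $L$.

\emph{Property (A2).} Let $\bar k,\bar h_i,P$ be given, with $P^+\neq\emptyset$. For a finite group $E$ containing all $\bar k^\omega$, $\omega\in P$, put $E_i=E\cap\bar h_iE\bar h_i^{-1}$. It suffices to find such an $E$, a homomorphism $\psi:E\to G$ injective on some $E_i$, and elements $h_i\in G$ with
\begin{equation}\label{fusion}
\psi(e^{\bar h_i})=\psi(e)^{h_i}\qquad\text{for all $i$ and all }e\in E_i.
\end{equation}
Indeed, induction along the tree gives $\psi(\bar k^\omega)=\psi(\bar k)^\omega$ for $\omega\in P$. By (A2) in $G$, the required relators are killed by $\psi$, and they lie in every $E_i$.

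Suppose that the group $E$ generated by the $\bar k^\omega$ has a lift $\psi$. The two maps $e\mapsto\psi(e)$ and $e\mapsto\psi(e^{\bar h_i})$ are conjugate to lifts of $E_i$. So Lemma \ref{lifts} gives \eqref{fusion}.

Otherwise enlarge $E$ to the stabilizer $S/R$ of an apex $\bar v$. If all $\bar h_i$ lie in $E$, there is nothing to prove, as $E$ has class at most $c$. Let $\bar h_i\notin E$. Then $E_i$ fixes the distinct apices $\bar v$ and $\bar h_i\bar v$. At the point where a geodesic between them leaves the first cone, $E_i$ has a lift contained in $S$. The same holds for $E_i^{\bar h_i}$.

For kind (II), take $\psi=\varphi$. If $\bar h_i\notin E$, then by \eqref{retract} its restrictions to $E_i$ and $E_i^{\bar h_i}$ are conjugate to lifts. They are therefore injective, and Lemma \ref{lifts} gives \eqref{fusion}. If $\bar h_i\in E$, take $h_i=\varphi(\bar h_i)$.

For kind (I), let $\bar K$ be the image of the maximal finite subgroup of $S$. It is normal in $E$, and it contains $E_i$ and $E_i^{\bar h_i}$ whenever $\bar h_i\notin E$. Starting at a point of $P^+$ and moving along $P$, we see that all $\bar k^\omega$ lie in $\bar K$. Since $\bar K$ has a lift, this case has already been treated.

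\emph{Property (A4).} Let $\bar k^2\bar\sigma\bar k=\bar\tau$, with $E=\langle\bar\sigma,\bar\tau\rangle$ elementary. Apply Lemma \ref{triangle} to an orbit in the core if $E$ is finite, and to the axis otherwise. If the overlap is infinite, $\bar k$ preserves the axis and we are done. So the three elements move a common point by $O(1)$. Unless they fix an apex, they have lifts with $k^2\sigma k=\tau$.

Follow a geodesic from that point to the core of $E$ if $E$ is finite, and to a limit point of $E$ otherwise. If it reaches depth $\rho/2$, then $\sigma,\tau$ lie in some $S$. If it does not, then $\langle\sigma,\tau\rangle$ is elementary: in the finite case it is a lift of $E$, and in the infinite case Lemma \ref{basic}(2) applies. By (A4) in $G$ and Lemma \ref{closed}, the group $\langle k,\sigma\rangle$ is elementary or contained in some $S$. Its image is elementary.

\emph{Property (A5).} We first show that, for $s\in G$ and $z\in\dot X$,
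\begin{equation}\label{noflip}
|z-s^2z|=O(1)\quad\text{implies}\quad|z-sz|=O(1).
\end{equation}
At bounded depth this follows from Lemma \ref{basic}(3). At greater depth $s^2$ lies in the stabilizer $S$ of the cone. Then $s\in S$, because either $s\in\langle s^2\rangle$ or the axis of $s$ lies in $Y\cap sY$. Lemma \ref{basic}(3) gives $|w-sw|_Y\leq|w-s^2w|_Y+1$ for $w\in Y$, and \eqref{noflip} follows from \eqref{cone}.

Now let $\bar s,\bar s'$ be as in (A5). The element $\bar s$ coarsely reverses the middle half of the given segment. It moves a point $\bar z$ near the midpoint by $O(1)$, and $\bar s^2$ moves the whole middle half by $O(1)$. Put $\kappa=D_2/1000$. A point of the segment at distance $\kappa$ from $\bar z$ is moved by $2\kappa+O(1)$ under $\bar s$. If no apex were within $10\kappa$ of $\bar z$, the ball $B(\bar z,5\kappa)$ would lift isometrically. This contradicts \eqref{noflip} when $D_2$ is large in terms of $\delta$, and we choose $D_2$ accordingly.

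So there is an apex $\bar v$ within $10\kappa$ of $\bar z$. Since apices are $2\rho$ apart, both $\bar s$ and $\bar s'^2$ fix $\bar v$. By the same argument $\bar s'$ fixes some apex, so it has odd order. Hence it fixes $\bar v$, and $\langle\bar s,\bar s'\rangle$ is finite.
\end{proof}

\subsection{The effect on Engel sequences}
In the next lemma $d_j$ is measured in the original metric of $X$, and $\bar d_j$ in $\bar X$.

\begin{lemma}\label{forward}
Let $(y,y_0)$ be a conjugate pair in $G$ with $d_j\geq D_0$.
\begin{enumerate}
\item Suppose that the pair moves a point of $\lambda X$ by $O(1)$. Then for some $t\leq j+\log_2L+O(1)$, either $H_t$ lies in one of the groups $S$, or $\bar d_t\geq D_0$.
\item Suppose that the pair moves a point of $X$ by $O(1)$ in the original metric, and that $y$ has finite order. Then for some $t\leq j+\log_2L+O(1)$ we have $d_t\geq L/3$, the group $H_t$ is $\langle y\rangle*\langle y_t\rangle$, and $KH_t$ is a stabilizer of kind (II).
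\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $i$ be the first index with $\lambda d_i\geq1$. By Lemma \ref{double}, $i\leq j+\log_2L+O(1)$ and $\lambda d_i=O(1)$. The element $g=yy_{i+a}$ is an alternating product of $2^{a+1}$ letters $y^{\pm1}$, $y_i^{\pm1}$. So $\|g\|\geq2^a$ in $\lambda X$.

Suppose that three consecutive translates of the bridge on its axis run along some $Y$ in $\mathcal Q$. The middle one is taken to its neighbours by elements $\omega y^{\pm1}\omega^{-1}$ and $\omega y_i^{\pm1}\omega^{-1}$ with $\omega\in H_i$. As the bridge has length at least $1\geq10\Delta_0$, both elements stabilize $Y$. Hence $H_i\leq S$.

Otherwise the axis has overlap $O(1)$ with every $Y$, independently of $a$. By Lemma \ref{quasi}, $2^a=O(\|\bar g\|)$. On the other hand, $\|\bar g\|\leq2\bar d_{i+a}+O(1)$. So $\bar d_{i+a}\geq D_0$ for some absolute $a$.

(2) Take $j$ minimal, so that $d_j=O(1)$. By Lemma \ref{double} there is $i=j+\log_2L+O(1)$ with $L\leq d_i\leq3L$. Then $(y,y_{i-m})$ is a frame, and $t=i$ or $t=i-1$ will do.
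\end{proof}

\section{On conciseness of Engel words}

\subsection{The limit group}
Let $N$ be a large integer and let $p\geq2^NL^2$ be a sufficiently large prime. Let $G_0$ be the free group of rank two, acting on its Cayley tree $X_0$ with edges of length $2^{-N}$. Proposition \ref{step} gives admissible actions of successive quotients $G_i$ on spaces $X_i$.

The first step involves only kind (I), so the finite subgroups of $G_1$ have order at most $p$. In the step from $G_1$ to $G_2$ we may therefore use any $c'$ between $c_0$ and $c$, and the groups $K$ of kind (II) are trivial. In all other steps we use $c$. Let $G_\infty$ be the direct limit. Each step multiplies displacements by at most $\lambda$. So every element eventually acquires finite order, and $G_\infty$ has exponent $p$.

Call a noncommuting small pair in $G_0$ \emph{exceptional}. The number of conjugacy classes of exceptional pairs is finite and depends only on $N$.

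\begin{proposition}\label{bound}
There is $n_0$, independent of $N$, $p$ and $c'$, such that every conjugate pair in $G_\infty$ satisfies $y_{n_0}=y$ or is the image of an exceptional pair.
\end{proposition}
\begin{proof}
The pair has a small preimage in some $G_l$. Take $l$ minimal. If $l=0$, the preimage is exceptional or has $y_0=y$. Let $l=i+1$. By Lemma \ref{basic}(1), it suffices to find a suitably bounded $j$ such that $H_j$ is elementary for a preimage in one of the approximating groups.

We may assume that the small pair in $G_{i+1}$ fixes no apex. It then has a lift $(y,y_0)$ in $G_i$ which moves a point of $\lambda X_i$ by $O(1)$. The element $y_0$ is conjugate to a lift of $\bar y$. By Lemma \ref{lifts}, either $(y,y_0)$ is a conjugate pair or $\|y\|\geq L$. It is not small, by the choice of $l$. Hence $\|y\|\geq D_3$, or the pair is conjugate and $d_0\geq D_0$. Replace $y_0$ by $y_1$ if the pair is not conjugate. By Lemma \ref{separate}, we may now assume that $d_j\geq D_0$ in $X_i$ for some $j=O(C)$.

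Apply Lemma \ref{forward}(1) to $G_i$ and then to $G_{i+1}$. For some $t\leq j+2\log_2L+O(1)$, either $H_t$ is finite in $G_{i+2}$, or $d_t\geq D_0$ in $X_{i+2}$. Since $\|y\|\leq D$ in $X_{i+1}$, the image of $y$ in $G_{i+2}$ has finite order. In the second case Lemma \ref{forward}(2) therefore shows that $H_{t'}$ is finite in $G_{i+3}$ for some $t'\leq t+\log_2L+O(1)$.
\end{proof}

\begin{lemma}\label{index}
Every exceptional pair has an index $M$ such that, in $G_1$, the group $H_M=\langle y\rangle*\langle y_M\rangle$ is a stabilizer of kind (II). If $y$ and $y_0$ have word length at most $a$, then
\[
N+2\log_2L-\log_2a-O(1)\leq M\leq N+2\log_2L+O(1).
\]
\end{lemma}
\begin{proof}
In the tree $X_0$ the axes of $y$ and $y_0$ share a segment of length less than $2\|y\|$, since otherwise a commutator of these elements would fix a point. The axes of $y$ and $y_j$ cannot share a segment of length exactly $\|y\|$, since then one of $y_jy^{\pm1}$ would fix a point. As in the proof of Lemma \ref{separate}, the axes of $y$ and $y_2$ are disjoint. From then on their distance at least doubles at each step. Thus $d_j\geq D_0$ for some $j\leq N+O(1)$.

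No $H_j\leq G_0$ is cyclic, and $y$ has order $p$ in $G_1$. Apply Lemma \ref{forward}(1) to $G_0$ and Lemma \ref{forward}(2) to $G_1$. This gives $M$ and the upper bound. For the lower bound, $y_M$ has word length at most $2^{M+1}a$, so in $X_1$ we have $L/3\leq d_M\leq\lambda2^{M+2-N}a+O(1)$.
\end{proof}

Choose $M$ to be constant on conjugacy classes of pairs. It does not depend on $c'$, and $y_{M+c'}=y$ in $G_2$. There is an exceptional pair with $a=3$. Hence the largest index $M^*$ satisfies
\begin{equation}\label{max}
|M^*-N-2\log_2L|\leq B
\end{equation}
for an absolute integer $B$. This is the constant used to define $c$.

\subsection{A central extension}

\begin{proposition}\label{central}
Let $(y,y_0)$ be an exceptional pair of index $M$. There is a central extension $\tilde G$ of $G_\infty$ by a group $Z$ of order $p$ such that $\tilde G$ has exponent $p$ and $y_{M+c'}\neq y$ for the preimages of this pair in $\tilde G$.
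\end{proposition}
\begin{proof}
Note first that $y_j^{-1}y$, for $j\geq1$, is unchanged when $y$ and $y_0$ are multiplied by central elements.

We construct central extensions $\tilde G_i$ of $G_i$ by $Z$ whose finite subgroups have exponent dividing $p$, starting from $\tilde G_1=G_1\times Z$. Write $\tilde S$ for the preimage of $S$. Suppose that, for one member of each orbit of $\mathcal Q$, we can find $\tilde R\trianglelefteq\tilde S$ which maps isomorphically onto $R$ and has $\tilde S/\tilde R$ of exponent $p$. Extend this choice by conjugation, and apply Theorem \ref{sc} to $\tilde G_i$ acting on $\lambda X_i$. In the resulting group $\tilde G_{i+1}$, the subgroup $Z$ survives by Theorem \ref{sc}(2), and $\tilde G_{i+1}/Z=G_{i+1}$. A finite subgroup of $G_{i+1}$ has a lift or lies in some $S/R$, so the condition on the exponent persists.

For kind (I), the virtually cyclic group $\tilde S$ has class at most $c+1<p$. The proof of Lemma \ref{basic}(1) shows that $\tilde R=\tilde S^p$ works.

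For kind (II) and $i\geq2$, choose preimages of the two elements of a frame. They have order $p$, so the groups $\tilde H_j$ generated by their Engel sequence map isomorphically onto the free products $H_j$. Let $\tilde K$ be the preimage of $K$. By Lemmas \ref{kernel} and \ref{basic}(1), $[K,{}_c\,H_c]=1$. So $\tilde H_c$ stabilizes a normal series of $\tilde K$ of length $c+1$, and induces on $\tilde K$ a nilpotent group of class at most $c$. As $m\geq2c$, the two generators of $\tilde H_m$ act alike on $\tilde K$. Hence $\tilde R=(\tilde H_m)_{[c]}$ centralizes $\tilde K$ and is normal in $\tilde S$. The quotient has exponent $p$ by the analogue of \eqref{embed}.

For kind (II) and $i=1$, take $\tilde R=R\times1$, except on the orbit of $S=H_M$. There Lemma \ref{magnus}(2) provides a homomorphism $\chi:R\to Z$ which is trivial on $S_{[c'+1]}$ and nontrivial on $y_{M+c'}^{-1}y$. It is $S$-invariant. Put
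\[
\tilde R=\{(r,\chi(r)^{-1}):\ r\in R\}.
\]
Then $\tilde S/\tilde R$ is a quotient of $S/S_{[c'+1]}\times Z$, so it has exponent $p$. In $\tilde G_2$, the element $y_{M+c'}^{-1}y$ is a generator of $Z$. The direct limit of the $\tilde G_i$ is the required group.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main3}]
We treat the word $[x,{}_{n+1}\,y]$, where $n>n_0$ is large. Choose $N$ so that
\[
0\leq n-c_0-(N+2\log_2L+B)<1.
\]
Let $b-1$ be the number of conjugacy classes of exceptional pairs; it does not depend on $p$. For a large prime $p$, construct $G_1$ and put $c'=n-M^*$. By \eqref{max}, $c_0\leq c'\leq c$. Complete the construction with this $c'$, and apply Proposition \ref{central} to a pair of index $M^*$.

Consider a conjugate pair in $\tilde G$. If its image in $G_\infty$ does not come from an exceptional pair, then $y_{n-1}\in yZ$ by Proposition \ref{bound}, and so $y_n=y$. If it does, then $y_n^{-1}y\in Z$, and this element is determined by the conjugacy class of the exceptional pair. For the chosen pair it is nontrivial. By \eqref{engel}, the word $[x,{}_{n+1}\,y]$ has at most $b$ values in $\tilde G$, and they generate $Z$.
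\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take a nonprincipal ultraproduct, over $p$, of the groups in Theorem \ref{main3}. It is torsion-free. By \L o\'s's theorem, the Engel word has at most $b$ values in it, all central and not all trivial. The subgroup generated by two elements giving a nontrivial value has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $c'=c$. Call a pair a $u$-pair if it arises as in \eqref{engel} from a value $x$ of $u$. Fix a nontrivial $u$-value in $G_0$ and a generator not commuting with it. For large $N$ the resulting $u$-pair is exceptional, and by Lemma \ref{index} its index tends to infinity with $N$, uniformly in $p$.

Among the exceptional pairs whose images in $G_\infty$ are $u$-pairs, choose one with the largest index $M$. Put $n=M+c$, which exceeds $n_0$ for large $N$, and apply Proposition \ref{central} to this pair. Values of $u$ in $G_\infty$ lift to values of $u$ in $\tilde G$. So, as in the proof of Theorem \ref{main3}, the word $[u,{}_{n+1}\,y]$ has at most $b$ values in $\tilde G$, and they generate $Z$.

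For fixed $N$, the number $n$ is bounded independently of $p$, so it is constant on an infinite set of primes. An ultraproduct over this set shows that $[u,{}_{n+1}\,y]$ is not concise. Letting $N$ grow gives infinitely many such $n$.
\end{proof}

\end{document}
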